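# A differential criterion for split bundles and complete intersections in projective space

Claude

*Autonomous unpublished manuscript*

**Résumé.** Un fibré holomorphe de rang $r$ sur $\mathbb P^n$, $n\ge 3r-3$, est somme de fibrés en droites dès que $r-1$ de ses modules de cohomologie intermédiaire consécutifs sont nuls. En rang deux, un seul module suffit. Une sous-variété lisse de codimension $c$ de $\mathbb P^n$, $n\ge 8^c$, est une intersection complète dès que $(c+1)2^c$ modules consécutifs de son faisceau structural sont nuls.

**Abstract.** We prove that a holomorphic bundle of rank $r$ on $\mathbb P^n$, $n\ge 3r-3$, is a sum of line bundles as soon as any $r-1$ consecutive intermediate cohomology modules vanish. In rank two a single module suffices. Likewise, a submanifold of codimension $c$ in $\mathbb P^n$, $n\ge 8^c$, is a complete intersection as soon as $(c+1)2^c$ consecutive intermediate modules of its structure sheaf vanish. In particular, Hartshorne's conjecture holds for arithmetically Cohen–Macaulay varieties of any degree, provided the dimension is large relative to the codimension. The proofs consist in differentiating the matrices of a free complex and taking traces.

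## 1. Introduction

The Koszul–Malgrange theorem and its extension to coherent sheaves by Pali [Pa] reduce the existence of holomorphic objects to the equation $\bar\partial^2=0$. They do not say when this equation has global solutions. On $\mathbb P^n$ this question is wide open in small rank (see the survey [ABH]). Hartshorne [Ha] conjectured that only the obvious solutions exist: a holomorphic bundle of rank two should split if $n\ge7$, and a submanifold of codimension $c$ should be a complete intersection if $n>3c$.

The known splitting criteria that do not bound degrees or Chern classes use the modules $H^i_*(E)=\bigoplus_kH^i(\mathbb P^n,E(k))$. Horrocks [Ho] requires them to vanish for all $0<i<n$. For rank $r\le n$, the syzygy theorem of Evans and Griffith [EG1] requires this only for $1\le i\le r-1$. Much less is known when the vanishing occurs away from the ends. Kumar, Peterson and Rao [KPR] assume it for all $2\le i\le n-2$. Malaspina and Rao [MR] allow, in rank two, one further nonzero pair $H^k_*,H^{n-k}_*$ with $n\ge 4k$. We show that, for $n\ge 3r-3$, the position of the $r-1$ vanishing modules is irrelevant.

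We then prove an analogue for submanifolds of any codimension. There the conjecture is known when $n$ is large relative to the degrees [BEL] or to the number [Fa] of the equations. For arithmetically Cohen–Macaulay varieties it is known in codimension two and three [Ha], and in the linkage class of a complete intersection [HU]. I know of no earlier bound on $n$ for these varieties that depends only on the codimension. The conjectures themselves, with no vanishing hypothesis, are not settled here.

As in [Pa], we differentiate the matrices of a free complex and complete them by a triangular recursion. Here the derivative is holomorphic, and it represents the Atiyah class [At], as in [AL]. Several other ideas are borrowed. Recovering eigenvalues from the Koszul complex of a vector field goes back to Bott [Bo] and Carrell–Lieberman [CL]. Trace identities obtained by antisymmetrization are due to Procesi [Pr] and Razmyslov. Exterior powers of monads are used in [KPR], and the groups $H^p(\Omega^p\otimes E)$ appear in Ein's proof [Ei] of the Evans–Griffith criterion.

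## 2. Gaps in the cohomology of coherent sheaves

We work over $\mathbb C$. A bundle is *split* if it is a direct sum of line bundles. Chern classes on $\mathbb P^n$ are identified with integers. Let $\mathcal F$ be a vector bundle on $\mathbb P^n$ or the structure sheaf of a closed connected submanifold, and let $d$ be the dimension of its support.

**Definition.** The sheaf $\mathcal F$ has a *gap of length $g\ge1$ at $j$* if $1\le j\le d-g$ and
$$H^j_*(\mathcal F)=H^{j+1}_*(\mathcal F)=\dots=H^{j+g-1}_*(\mathcal F)=0 .$$

**Theorem 1.** *Let $E$ be a holomorphic vector bundle of rank $r\ge2$ on $\mathbb P^n$ with a gap of length $r-1$ at some $j$.*

*(A) $E$ has the Chern classes of a split bundle of rank $r$.*

*(B) If $n\ge 3r-3$, then $E$ is split.*

*(C) With no condition on $n$, $E$ is split if $r\le3$, or $j\le2$, or $j\ge n-r$.*

The case $j=1$ is the Evans–Griffith criterion. The case $j=2$ contains the criterion of [KPR] for $r\le n-2$. The length $r-1$ cannot be lowered in (A) or (C): for odd $n\ge5$, the null correlation bundle has rank $r=n-1$ and a gap of length $r-2$ at $2$. When $r+4\le n\le 3r-4$ and $2<j<n-r$, we obtain only (A).

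**Corollary 1.** *A rank two bundle $E$ on $\mathbb P^n$, $n\ge2$, is split if and only if $H^i_*(E)=0$ for at least one $i$ with $0<i<n$.*

Thus any holomorphic structure on a topologically nonsplit rank two bundle has nonzero cohomology modules in every intermediate degree.

**Corollary 2.** *A submanifold $Y\subset\mathbb P^n$ of codimension two, $n\ge6$, is a complete intersection if and only if $H^i_*(\mathcal O_Y)=0$ for at least one $i$ with $0<i<n-2$.*

Indeed, by the Barth–Larsen theorem and Serre's construction [Ha], there is an exact sequence $0\to\mathcal O\to E\to\mathcal I_Y(k)\to0$ with $E$ locally free. It gives $H^{i+1}_*(E)\cong H^i_*(\mathcal O_Y)(k)$ in the stated range.

## 3. Proof of Theorem 1

### 3.1. First step: a short free complex

Put $S=\mathbb C[x_0,\dots,x_n]$ and $\mathfrak m=(x_0,\dots,x_n)$. A *minimal complex* is a bounded cochain complex $(L,\varphi)$ of finitely generated graded free $S$-modules with $\varphi L\subset\mathfrak mL$. It is a *model* of $\mathcal F$ if the associated complex of sheaves $\widetilde L$ is quasi-isomorphic to $\mathcal F$. The following construction is that of Horrocks' monads.

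**Lemma 3.1.** *If $\mathcal F$ has a gap of length $g$ at $j$, it has a model concentrated in degrees $j+g-n\le t\le j-1$.*

*Proof.* Let $C=\bigoplus_kR\Gamma(\mathbb P^n,\mathcal F(k))$, a complex of graded $S$-modules. The module $H^0(C)$ is finitely generated. By Serre vanishing and duality, $H^i(C)$ has finite length for $0<i<d$. So $\tau_{<j}C$ has a bounded minimal free resolution $L$, which is a model of $\mathcal F$ and vanishes in degrees $\ge j$.

We have $R\Gamma_{\mathfrak m}C=0$, and the cohomology of $\tau_{\ge j}C$ is $\mathfrak m$-torsion. Hence $H^i_{\mathfrak m}(L)=H^{i-1}(\tau_{\ge j}C)$, which is zero for $i\le j+g$.

Let $t$ be the least degree with $L^t\neq0$. By minimality, $\varphi$ kills the socle of $H^{n+1}_{\mathfrak m}(L^t)$, so $H^{n+1+t}_{\mathfrak m}(L)\ne0$. Therefore $t\ge j+g-n$. $\square$

For a minimal complex we write
$$L^t=\bigoplus_\lambda W^t_\lambda\otimes S(\lambda),\qquad W=\bigoplus_{t,\lambda}W^t_\lambda,\qquad n_\lambda=\sum_t(-1)^t\dim W^t_\lambda .$$
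The nonzero spaces $W^t_\lambda$ are the *blocks*, and the integers $\lambda$ that occur are the *twists*. We regard $W$ as a super vector space by the parity of $t$, and write $\operatorname{str}$ for the supertrace. The component of $\varphi$ from $W^t_\lambda$ to $W^{t+1}_\mu$ is a matrix of forms of degree $\mu-\lambda$. It is zero unless $\mu>\lambda$.

A *chain of length $k$* is a sequence of blocks
$$W^t_{\lambda_0},\ W^{t+1}_{\lambda_1},\ \dots,\ W^{t+k}_{\lambda_k},\qquad \lambda_0<\lambda_1<\dots<\lambda_k .$$
We denote by $p(L)$ the largest length of a chain.

### 3.2. Second step: differentiating the matrices

Let $K=S\otimes\Lambda(dx_0,\dots,dx_n)$ be the algebra of polynomial forms, with $k$-forms placed in degree $-k$. Its differential $\delta$ is contraction with the Euler field $\sum x_i\,\partial/\partial x_i$. Give $x_i$ and $dx_i$ weight one, and let $\partial$ be the exterior derivative. On forms of weight $w$, Cartan's formula reads
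$$\delta\partial+\partial\delta=w. \tag{1}$$

Let $K_p\subset K$ be the subcomplex spanned by the $k$-forms with $k\le p$, and put
$$A_p(L)=K_p\otimes_S\operatorname{End}_S(L).$$
Its differential is $\delta+\Phi$, where
$$\Phi(\omega\otimes\psi)=(-1)^{\deg\omega}\,\omega\otimes[\varphi,\psi]$$
and the bracket is the graded commutator.

Let $Z_p(L)$ be the space of cocycles in $A_p(L)$ of total degree zero whose entries from twist $\lambda$ to twist $\mu$ have weight $\mu-\lambda$. Then $Z_p\subset Z_{p+1}$ and $Z_pZ_q\subset Z_{p+q}$. Setting $x=dx=0$ in $f\in Z_p(L)$ gives an endomorphism $\bar f$ of $W$, its *symbol*. The symbol is multiplicative.

We say that an endomorphism of $W$ has *order at most $p$* if it is the symbol of an element of $Z_p(L)$. The identity has order zero. Let $D$ be the endomorphism acting by $\lambda$ on $W^t_\lambda$.

**Lemma 3.2.** *(A) $D$ has order at most one.*

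*(B) Every endomorphism $u$ of $W$ preserving the blocks has order at most $p(L)$.*

*Proof of (A).* Write $\varphi_i=\partial\varphi/\partial x_i$. Euler's formula gives $D\varphi-\varphi D=\sum x_i\varphi_i$. Differentiating $\varphi^2=0$ gives $[\varphi,\varphi_i]=0$. These two relations say that
$$\theta=D+\sum_i dx_i\otimes\varphi_i \tag{2}$$
belongs to $Z_1(L)$.

*Proof of (B).* We construct $f_k\in K^{-k}\otimes\operatorname{End}^k(L)$ satisfying the weight condition and
$$f_0=u,\qquad \delta f_{k+1}+\Phi f_k=0 .$$
We also require that $f_k$ have nonzero entries only from the first block to the last block of a chain of length $k$.

Suppose $f_0,\dots,f_k$ are constructed. Composing with $\varphi$ adds a step at one end of a chain. So $\Phi f_k$ has nonzero entries only along chains of length $k+1$, and these entries have positive weight. Moreover $\delta\Phi f_k=-\Phi\delta f_k=0$, because $\delta f_0=0$ and $\Phi^2=0$. Define $f_{k+1}$ by applying $-\partial/w$ to each entry of weight $w$ of $\Phi f_k$. By (1), it has the required properties.

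We have $f_k=0$ for $k>p(L)$. So $\sum f_k$ lies in $Z_{p(L)}(L)$ and has symbol $u$. $\square$

### 3.3. Third step: trace identities

Each $f\in Z_p(L)$ has a class $[f]$ in the hypercohomology group $\mathbb H^0(\mathbb P^n,\widetilde{A_p(L)})$.

**Lemma 3.3.** *If $p\le n$ and $[f]=0$, then $\operatorname{str}\bar f=0$.*

*Proof.* The supertrace is a morphism of complexes $A_p(L)\to K_p$. It sends $f$ to the constant $\operatorname{str}\bar f$. So this constant has zero class in $\mathbb H^0(\widetilde K_p)$.

The term of degree $-k$ of $\widetilde K_p$ is a sum of copies of $\mathcal O(-k)$, which has no cohomology for $1\le k\le n$. Hence $H^0(\mathcal O)\to\mathbb H^0(\widetilde K_p)$ is an isomorphism, and the constant is zero. $\square$

The symmetric group $\mathfrak S_q$ acts on $L^{\otimes q}$ and on $W^{\otimes q}$ with the Koszul signs. For $y\in\mathbb P^n$, let $H_y$ be the cohomology of the fibre of $\widetilde L$ at $y$. It is a graded vector space.

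**Proposition 3.4.** *Let $e\in\mathbb C[\mathfrak S_q]$ be an idempotent with $e\,H_y^{\otimes q}=0$ for all $y\in\mathbb P^n$. If $u_1,\dots,u_q$ have orders at most $p_1,\dots,p_q$, and $\sum p_i\le n$, then*
$$\operatorname{str}\bigl(e\circ(u_1\otimes\dots\otimes u_q)\mid W^{\otimes q}\bigr)=0 .$$

*Proof.* The complex $N=eL^{\otimes q}$ is minimal. By the Künneth formula every fibre of $\widetilde N$ is acyclic, so $\widetilde N$ is locally contractible. Thus $\widetilde{A_p(N)}$ is acyclic for every $p$.

Choose $f_i\in Z_{p_i}(L)$ with symbol $u_i$, and put $p=\sum p_i$. Multiplication in $K$ gives a cocycle $f_1\otimes\dots\otimes f_q\in Z_p(L^{\otimes q})$. Composing it on both sides with $e$ gives an element of $Z_p(N)$, whose class is necessarily zero. Apply Lemma 3.3. $\square$

### 3.4. Fourth step: the twists are the Chern roots

Let $E$ be a bundle of rank $r\le n$ with a model $L$. For every integer $\lambda$, Whitney's formula gives
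$$\sum_kc_k(E(-\lambda))z^k\equiv\prod_\mu\bigl(1+(\mu-\lambda)z\bigr)^{n_\mu}\pmod{z^{n+1}}. \tag{3}$$

**Lemma 3.5.** *Let $W^t_\lambda$ be a block, let $\varepsilon=(-1)^t$, and let $1\le q\le r+1$. If $q\,p(L)+r+1-q\le n$, then*
$$\binom{\varepsilon}{q}\,c_{r+1-q}(E(-\lambda))=0 .$$

*Proof.* Choose a basis of $W$ adapted to the blocks. Let $u$ be the coordinate projector onto one basis vector of $W^t_\lambda$. Exterior powers are taken in the graded sense. An even eigenvector with eigenvalue $\alpha$ then contributes a factor $1+\alpha$ to $\sum_k\operatorname{str}\Lambda^k$, and an odd one contributes $(1+\alpha)^{-1}$. For indeterminates $v,z$ we obtain
$$\sum_k\operatorname{str}\Lambda^k\bigl(vu+z(D-\lambda)\bigr)=(1+v)^\varepsilon\prod_\mu\bigl(1+(\mu-\lambda)z\bigr)^{n_\mu}.$$

By (3), the coefficient of $v^qz^{r+1-q}$ on the right is the number in the statement.

On the left, this coefficient is a sum of supertraces of the form considered in Proposition 3.4. Here $e$ is the antisymmetrizer of $\mathfrak S_{r+1}$, there are $q$ factors $u$, and there are $r+1-q$ factors $D-\lambda$. Since $H_y=E_y$, we have $eH_y^{\otimes(r+1)}=\Lambda^{r+1}E_y=0$. By Lemma 3.2, the orders add up to at most $n$. So all these supertraces vanish. $\square$

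**Proposition 3.6.** *Suppose that $p(L)+r\le n$. Then $n_\lambda\ge1$ for every twist $\lambda$, and $E$ has the Chern classes of the rank $r$ bundle $\bigoplus\mathcal O(\lambda)^{n_\lambda}$.*

*Proof.* Write $\sum c_k(E)z^k=\prod_{i=1}^r(1+\alpha_iz)$ with $\alpha_i\in\mathbb C$. Lemma 3.5 with $q=1$ gives
$$\prod_i(\alpha_i-\lambda)=c_r(E(-\lambda))=0$$
for every twist $\lambda$. So every twist is one of the $\alpha_i$.

Computing the Chern character in two ways gives
$$\sum_\lambda n_\lambda\lambda^k=\sum_i\alpha_i^k\qquad(0\le k\le n).$$
There are at most $r\le n$ distinct roots. By Vandermonde's determinant, every root is a twist and $n_\lambda$ is its multiplicity. $\square$

### 3.5. Fifth step: end of the proof of Theorem 1

By Lemma 3.1, $E$ has a model $L$ concentrated in degrees $[-a,b]$, where
$$b=j-1,\qquad a=n-r-j+1 .$$
In particular $p:=p(L)\le a+b=n-r$. Proposition 3.6 proves (A).

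*Proof of (B).* If every block has even degree, then $\varphi=0$, so $L=L^0$ and $E$ is split. Suppose instead that an odd block exists. Among the twists of odd blocks, choose $\lambda$ with $\nu=n_\lambda$ minimal.

A chain of length $p$ involves $p+1$ distinct twists, each of multiplicity at least one. At least $p/2$ of them are twists of odd blocks, and these have multiplicity at least $\nu$. Therefore
$$r=\sum_\mu n_\mu\ge p+1+(\nu-1)\frac p2,\qquad\text{that is,}\qquad(\nu+1)p\le2r-2 .$$
Since $\nu\ge1$, it follows that
$$(\nu+1)p+r-\nu\le3r-3\le n .$$

We may thus apply Lemma 3.5 with $\varepsilon=-1$ and $q=\nu+1$. As $\binom{-1}{q}=\pm1$, it gives $c_{r-\nu}(E(-\lambda))=0$. But Proposition 3.6 gives
$$c_{r-\nu}(E(-\lambda))=\prod_{\mu\ne\lambda}(\mu-\lambda)^{n_\mu}\ne0,$$
a contradiction.

*Proof of (C).* We use the order ideal theorem of Evans and Griffith [EG2]:

> Let $M$ be a finitely generated $k$-th syzygy over a regular local ring containing a field, and let $\xi\in M\setminus\mathfrak mM$. Then the ideal $\{\ell(\xi):\ell\in M^*\}$ is the unit ideal or has height at least $k$.

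We prove by induction on $r$ that a rank $r$ bundle is split if it has a model in degrees $[-a,b]$ with $a\geq 0$, $0\le b\le1$ and $a+b+r\le n$. The case $r=1$ is trivial, so let $r\ge2$.

We have $H^t_{\mathfrak m}(L)=0$ for $t\le n-a$, and the cohomology of $L$ in negative degrees has finite length. The lowest nonzero such cohomology module would coincide with local cohomology. So $L$ is exact in negative degrees.

Let $\lambda$ be the largest twist. Then $\varphi$ vanishes on each $W^t_\lambda$. For $t<0$, a nonzero vector of $W^t_\lambda$ would be a boundary, contrary to minimality. Hence
$$\dim W^0_\lambda-\dim W^1_\lambda=n_\lambda\ge1,$$
and we can choose $\xi\in W^0_\lambda\setminus\{0\}$. It defines a section of $E(-\lambda)$.

The vector $\xi$ is a minimal generator of $M=\operatorname{coker}(L^{-1}\to L^0)$. The exact sequence
$$0\to E\to\widetilde M\to\widetilde L^1\to0$$
shows that $M$ is locally free away from $\mathfrak m$. Its depth at $\mathfrak m$ is at least $n+1-a\ge r+1$. So $M_{\mathfrak m}$ satisfies Serre's condition $S_{r+1}$ and is an $(r+1)$-th syzygy.

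If the section $\xi$ had a zero, its zero set would have codimension at most $r$. The order ideal of $\xi$ would vanish on the cone over this set, contradicting the theorem above. So $\xi$ vanishes nowhere.

The bundle $E/\mathcal O(\lambda)$ has the model $L/S\xi$, and is split by induction. Since $H^1_*(\mathcal O)=0$, the bundle $E$ is split.

This settles the case $j\le2$. If $j\ge n-r$, then $a\le1$, and we apply the same statement to $E^*$ and the dual model. Finally, if $r\le3$ and $n<3r-3$, then $a+b\le2$, so $a\le1$ or $b\le1$. $\square$

## 4. A complete intersection theorem in arbitrary codimension

The fibres of a resolution of $\mathcal O_Y$ also have bounded cohomology, so the same method applies to subvarieties. We have not tried to optimize the constants.

**Theorem 2.** *Let $Y\subset\mathbb P^n$ be a closed subscheme of pure codimension $c\ge1$. Then $Y$ is a complete intersection in each of the following cases.*

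*(A) $Y$ is smooth, $n\ge8^c$, and $\mathcal O_Y$ has a gap of length $(c+1)2^c$.*

*(B) $Y$ is an arithmetically Cohen–Macaulay local complete intersection, and $n\ge c\,(2^{c-1}+1)^2$.*

Put $\rho=2^{c-1}$. We need two lemmas.

**Lemma 4.1.** *Let $Y$ be a local complete intersection of codimension $c$, and let $L$ be a model of $\mathcal O_Y$ with $(\rho+1)^2p(L)\le n$. Then $Y$ is a complete intersection.*

*Proof.* For $y\notin Y$ we have $H_y=0$. For $y\in Y$, the local Koszul resolution shows that $H_y$ has dimension $\binom ck$ in degree $-k$. So its even and odd parts both have dimension $\rho$.

Let $e$ be a Young idempotent for the square diagram of side $\rho+1$, and put $q=(\rho+1)^2$. By the hook theorem ([BR]; see also [De, §1]), a super vector space $V$ satisfies $eV^{\otimes q}=0$ if and only if its even and odd parts both have dimension at most $\rho$. Thus $eH_y^{\otimes q}=0$ for all $y$.

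By Lemma 3.2 and Proposition 3.4, every diagonal endomorphism of $W$ has supertrace zero on $eW^{\otimes q}$. Each weight space of the diagonal torus in $eW^{\otimes q}$ has a single parity, so no cancellation is possible. Hence $eW^{\otimes q}=0$, and $\dim W\le2\rho=2^c$.

For $y\in Y$, the space $H_y$ already has dimension $2^c$. It follows that $L^{-k}$ has rank $\binom ck$ for all $k$. So $\mathcal O_Y$ is the cokernel of a map from a sum of $c$ line bundles to a line bundle. Its annihilator $\mathcal I_Y$ is therefore generated by $c$ forms. $\square$

**Lemma 4.2.** *Let $Y$ be smooth of codimension $c$, with $n\ge4c$. Let $L$ be a model of $\mathcal O_Y$, let $\theta$ be the cocycle (2), and put $g=(c+1)2^c$. There is a polynomial $P\in\mathbb C[T]$ of degree $2^c$ such that $P(\theta)^{c+1}\in Z_g(L)$ has zero class.*

*Proof.* For a bounded coherent complex $G$ on a projective manifold $X$, put
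$$\mathcal R(G)=\bigoplus_k\operatorname{Ext}^k_X(G,G\otimes\Omega_X^k).$$
This is a graded algebra. The Atiyah class $\operatorname{at}(G)\in\mathcal R^1(G)$ is natural in $G$ and compatible with derived pullback [BF]. The hyperplane class $h$ is central in $\mathcal R(G)$.

*Identification of $\theta$.* The inclusions $\Omega^k_{\mathbb P^n}[k]\to\widetilde K_k$ are quasi-isomorphisms compatible with products. So classes of elements of $Z_k(L)$ lie in $\mathcal R^k(\mathcal O_Y)$. By the Euler sequence, the class of $1\in Z_1(L)$ is a nonzero multiple of $h$.

Regard local sections of $\widetilde L$ as homogeneous functions on $\mathbb C^{n+1}\setminus\{0\}$. Their first jets are the pairs $(s,\omega)$ with $\delta\omega=Ds$, and the differential acts by
$$(s,\omega)\mapsto\bigl(\varphi s,\ \varphi\omega+(\partial\varphi)s\bigr).$$
The complex of jets is thus quasi-isomorphic to the shifted cone of $\theta:\widetilde L\to\widetilde K_1\otimes\widetilde L$. Hence $[\theta]=\pm\operatorname{at}(\mathcal O_Y)$.

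It now suffices to find a form $Q(T,h)$ of degree $2^c$, monic in $T$, with $Q(\operatorname{at}(\mathcal O_Y),h)^{c+1}=0$.

*An identity on $Y$.* Let $N$ be the normal bundle. By Barth's theorem [Ba], the restriction $H^k(\mathbb P^n,\mathbb C)\to H^k(Y,\mathbb C)$ is bijective for $k\le n-2c$. So the Chern classes of $N$, and hence those of each $\Lambda^kN^*$, are multiples of powers of $h$.

The Atiyah class of a bundle is represented by its curvature matrix, whose entries commute. The Cayley–Hamilton theorem therefore gives a form $Q_k(T,h)$ of degree $\binom ck$, monic in $T$, with
$$Q_k\bigl(\operatorname{at}(\Lambda^kN^*[k]),h\bigr)=0 .$$

Let $\iota:Y\to\mathbb P^n$ be the inclusion, and let $G=\iota^*\widetilde L$. This complex is an iterated extension of the $\Lambda^kN^*[k]$, $0\le k\le c$.

Annihilating polynomials multiply in extensions. Indeed, take a triangle $G'\to G_1\to G''$, with $Q'$ annihilating $\operatorname{at}(G')$ and $Q''$ annihilating $\operatorname{at}(G'')$. By naturality, $Q''(\operatorname{at}(G_1),h)$ factors through $G'\otimes\Omega_Y^l[l]$, where $l=\deg Q''$. Its composite with $Q'(\operatorname{at}(G_1),h)\otimes1$ is then zero. Consequently $Q=\prod_kQ_k$, which has degree $2^c$, annihilates $\operatorname{at}(G)$.

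*Return to $\mathbb P^n$.* Put $\pi=Q(\operatorname{at}(\mathcal O_Y),h)$. Its pullback $\iota^*\pi$ has coefficients in $\Omega^\bullet_{\mathbb P^n}|_Y$, and it becomes zero when these are projected to $\Omega_Y^\bullet$. So it lifts to a class with coefficients in the ideal generated by $N^*$. The $(c+1)$-th power of this ideal is zero, whence $\iota^*(\pi^{c+1})=0$.

The target of $\pi^{c+1}$ is $\iota_*(\Omega^g_{\mathbb P^n}|_Y)[g]$. By adjunction, a morphism to this object is determined by its derived pullback. Thus $\pi^{c+1}=0$. $\square$

*Proof of Theorem 2.* In case (B), take for $L$ the minimal free resolution of the homogeneous coordinate ring. It has length $c$, so $p(L)\le c$ and Lemma 4.1 applies.

In case (A), put $g=(c+1)2^c$. Lemma 3.1 gives a model $L$ with $p(L)\le n-g$. Let $u$ be a coordinate projector onto one basis vector of a block $W^t_\lambda$. By Lemma 3.2, it is the symbol of some $f\in Z_{n-g}(L)$. By Lemma 4.2, the cocycle $fP(\theta)^{c+1}\in Z_n(L)$ has zero class. Lemma 3.3 then gives
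$$0=\operatorname{str}\bigl(uP(D)^{c+1}\bigr)=(-1)^tP(\lambda)^{c+1}.$$

So every twist is a root of $P$. There are therefore at most $2^c$ twists, and $p(L)<2^c$. Since $(\rho+1)^2\le4^c$, we obtain
$$(\rho+1)^2p(L)\le8^c\le n,$$
and Lemma 4.1 applies again. $\square$
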